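# From W[1] to Polynomial Inapproximability: Clique versus Biclique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chalermsook et al. showed that Clique, Dominating Set and Maximum Balanced Biclique have no non-trivial FPT approximation, assuming Gap-ETH. The recent subexponential algorithms for 3-SAT contradict that hypothesis. Strong lower bounds for the first two problems are known from the hardness of W[1] alone. For Biclique, we know of no published result of this kind, even for a constant ratio.

We prove that, for every ε > 0, it is W[1]-hard under randomized reductions to distinguish graphs with a $k$-clique from graphs whose largest balanced biclique has fewer than $k^\varepsilon$ vertices per side. Hence Biclique has no $k^{1-\varepsilon}$-FPT-approximation unless Clique has a randomized FPT algorithm. The proof combines a noisy long code with a bound on the number of torsion cosets in a hypersurface of an algebraic torus.

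## 1 Introduction

An *FPT-approximation algorithm* may spend $t(k)\,\mathrm{poly}(n)$ time, where $k$ is the size of the solution sought, and its ratio is a function of $k$. For problems such as Clique and Biclique, ratio $k$ is trivial. The basic question is whether anything substantially better is possible.

Chalermsook et al. [CCK+17] gave a negative answer under Gap-ETH, and asked whether a weaker assumption such as FPT ≠ W[1] could support results of this kind. The question has become pressing, since algorithms refuting ETH, and therefore Gap-ETH, have now been announced [Ope26, Ant26].

Their most flexible hardness result is the *Clique versus Biclique* theorem: one cannot tell a graph with a large clique from a graph that lacks even a small biclique. It is the source of their bounds for Biclique and for bipartite Induced Matching, and it implies total inapproximability of Clique. It is also difficult to base on W[1]. Even exact Biclique was a long-standing open problem until the work of Lin [Lin15].

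**Our Results and Techniques.** We prove the Clique versus Biclique theorem from W[1], with an arbitrary polynomial gap.

**Theorem 1.1.** *Fix $0<\varepsilon<1$. There are a computable function $f$ and a randomized algorithm that, given an $n$-vertex graph $G_0$ and an integer $K$, runs in time $f(K)\,n^{O(1/\varepsilon)}$ and outputs a graph $G$ and an integer $k\le f(K)$. With probability at least $2/3$:*

- *(Completeness) If $\mathsf{Clique}(G_0)\ge K$, then $\mathsf{Clique}(G)\ge k$.*
- *(Soundness) If $\mathsf{Clique}(G_0)<K$, then $\mathsf{Biclique}(G)<k^\varepsilon$.*

**Corollary 1.2.** *For every $\varepsilon>0$, approximating Maximum Balanced Biclique within $k^{1-\varepsilon}$ is W[1]-hard under randomized reductions, even on bipartite graphs. The same holds for Maximum Induced Matching on bipartite graphs.*

The result has two limitations. The reduction is randomized, and it does not exclude every ratio $o(k)$. Section 6 discusses the second point.

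As in earlier reductions for Clique, a vertex of $G$ holds a short sketch of a purported $K$-clique. Two sketches together may reveal two vertices of $G_0$, whose adjacency is then tested. Bicliques cause two new difficulties.

First, the revealing pair must straddle the biclique. Pigeonhole arguments find such a pair within one large set of sketches, but not between two unrelated sets. We use a long code from which two sketches recover a *noisy* copy of the required vertices. Concentration of measure then gives a straddling pair.

Second, one side of a biclique may contain many conflicting sketches of the same kind, because vertices on the same side need not be adjacent. Our sketches are tuples of short integer vectors. A random alternating form forces the vectors on one side to have low rank, and we prescribe the histogram of the coordinates of each tuple. Two tuples with the same histogram determine a subtorus of a certain hypersurface. A theorem of Martínez [Mar19] then bounds the number of such tuples *independently of their length*. Lengthening the tuples thus enlarges the intended clique without increasing the number of conflicting sketches.

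**Previous Works.** Lin [Lin21] proved that constant-factor approximation of Clique is W[1]-hard. The ratio was raised to $k^{o(1)}$ by Karthik and Khot [KK22] and by Chen, Feng, Laekhanukit and Liu [CFLL25]. Very recently, Chen, Laekhanukit and Zheng [CLZ26] reached $k^{1-\varepsilon}$ with a deterministic reduction. We take the idea of recovery from two sketches from this line of work. Theorem 1.1 has the same gap as [CLZ26], with a soundness guarantee that also excludes bicliques.

| Problem | Ratio excluded | Assumption | Reference |
|---|---|---|---|
| Clique | $k^{1-\varepsilon}$ | FPT ≠ W[1] | [CLZ26] |
| Clique | every $o(k)$ | $k$-Clique Hypothesis | [Note26] |
| Biclique | exact | FPT ≠ W[1] | [Lin15] |
| Biclique | every $o(k)$ | Gap-ETH | [CCK+17] |
| Biclique | every $o(k)$ | Strongish Planted Clique | [MRS21] |
| Biclique | $k^{1-\varepsilon}$ | W[1] ⊄ randomized FPT | This paper |

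**Other Related Works.** Total inapproximability of Dominating Set under FPT ≠ W[1] is due to Karthik, Laekhanukit and Manurangsi [KLM19].

Several of our ingredients adapt familiar ideas. Long codes and noise come from [BGS98, Hås01], and amplification by dispersers from [Zuc96, CCK+17]. Ol'shanskii [Ols78] used random alternating maps to exclude large isotropic subspaces. Prescribing a histogram extends Behrend's device of prescribing a norm [Beh46]. Our packing lemma is an integer analogue of the reverse multiplication-friendly embeddings of [CCXY18].

**Organization.** Section 2 fixes notation. Section 3 proves the bound on histograms. Section 4 reduces Clique to an intermediate problem on integer vectors, and Section 5 derives the results for graphs.

## 2 Preliminaries

Logarithms are binary, and ⊕ is bitwise XOR. Spans and ranks are over $\mathbb Q$ unless stated otherwise.

### 2.1 FPT Approximation

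We use the gap formulation of [CCK+17]. A $k^{1-\varepsilon}$-FPT-approximation takes an instance and an integer $k$, runs in time $t(k)\,\mathrm{poly}(n)$ with $t$ computable, and distinguishes $\mathsf{OPT}\ge k$ from $\mathsf{OPT}<k^\varepsilon$. A problem is *W[1]-hard under randomized reductions* if exact Clique reduces to it by a bounded-error FPT reduction.

### 2.2 List of Problems

- $\mathsf{Clique}(G)$ is the largest size of a clique in $G$.
- $\mathsf{Biclique}(G)$ is the largest $r$ such that $K_{r,r}$ is a subgraph of $G$, not necessarily induced.
- $\mathsf{IM}(G)$ is the largest number of edges in an induced matching of $G$.

### 2.3 Elementary Facts

**Fact 2.1.** *An affine subspace of dimension $h$ contains at most $T^h$ points whose coordinates all belong to a given set of size $T$.*

Indeed, some $h$ coordinates determine the point.

**Fact 2.2.** *Let $P_0$ be fixed and $P$ uniformly random in $\{0,\dots,B-1\}^{h\times L}$. Then*
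$$\Pr[\dim\ker(P-P_0)\ge j]\le (2B)^{L^2}B^{-jh}.$$

*Proof.* The row space of $P-P_0$ is spanned by at most $L$ integer vectors with entries in $(-B,B)$, so there are at most $(2B)^{L^2}$ candidates for it. By Fact 2.1, each row falls in a fixed candidate of codimension at least $j$ with probability at most $B^{-j}$. ∎

Throughout, $c=1/4000$.

**Fact 2.3.** *Any two subsets of $\{0,1\}^m$ of size at least $2^{(1-c)m}$ are at Hamming distance at most $m/40$.*

*Proof.* Otherwise, the distance to the first set vanishes on the first set and exceeds $m/40$ on the second. On one of the two sets, it deviates from its mean by at least $m/80$ in a fixed direction. By McDiarmid's inequality, that set has density at most $e^{-m/3200}<2^{-cm}$. ∎

## 3 Bounding Rearrangements via Torsion Cosets

Two vectors are *rearrangements* of each other if they have the same multiset of coordinates.

A *subtorus* of $(\mathbb C^*)^s$ is a connected algebraic subgroup. A *torsion coset* is a translate of a subtorus by a point of finite order. Every torsion coset contained in an algebraic set $V$ lies in one that is maximal in $V$ under inclusion. We use the following result, obtained by summing the degree bounds in Martínez's first main theorem over all dimensions.

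**Theorem 3.1** ([Mar19, Theorem 1.3 of the arXiv version]). *Let $s\ge2$, and let $V\subseteq(\mathbb C^*)^s$ be the zero set of a nonconstant polynomial of degree at most $\delta$. Then $V$ has at most $s\,c_s\,\delta^s$ maximal torsion cosets, where*
$$c_s=\big((2s-1)(s-1)(2^{2s}+2^{s+1}-2)\big)^{s(s-1)}=2^{O(s^3)}.$$

**Lemma 3.2.** *There is an absolute constant $C_0$ with the following property. Let $U\subseteq\mathbb Q^N$ have a basis of $h\ge1$ vectors in $\{0,\dots,H-1\}^N$. Then any set of vectors in $U$ that are rearrangements of one another has size at most $2^{C_0h^3}H^{2h}$.*

The bound depends neither on $N$ nor on the magnitude of the vectors being counted.

*Proof.* Let $b_1,\dots,b_h$ be the basis, and let $\mathcal R$ be such a set. It is finite. After multiplying by a common denominator, we may write each $u\in\mathcal R$ as $\sum_i\alpha_i(u)b_i$ with $\alpha(u)\in\mathbb Z^h$. Define
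$$F(w_1,\dots,w_h)=\sum_{g=1}^N\prod_{i=1}^h w_i^{\,b_i(g)},\qquad V=\{(w,w')\in(\mathbb C^*)^{2h}:F(w)=F(w')\}.$$
The polynomial $F$ is nonconstant and has degree at most $hH$. For $T\in\mathbb C^*$, write $T^\alpha=(T^{\alpha_1},\dots,T^{\alpha_h})$. Then
$$F(T^{\alpha(u)})=\sum_g T^{u(g)},$$
and this Laurent polynomial is the same for all $u\in\mathcal R$.

Fix $u_0\in\mathcal R$. For each $u\in\mathcal R$, the subtorus $\{(T^{\alpha(u_0)},T^{\alpha(u)}):T\in\mathbb C^*\}$ lies in $V$. Choose a maximal torsion coset $\Gamma_u\subseteq V$ containing it. Since $\Gamma_u$ contains the identity, it is a group.

Suppose $\Gamma_u=\Gamma_{u'}$. Dividing within this group gives $(\mathbf 1,T^{\alpha(u)-\alpha(u')})\in V$ for every $T$. That is,
$$N=\sum_g T^{u(g)-u'(g)}\quad\text{for all }T\in\mathbb C^*.$$
The terms on the right have positive coefficients and cannot cancel, so $u=u'$. Thus $u\mapsto\Gamma_u$ is injective. Apply Theorem 3.1 with $s=2h$ and $\delta=hH$. ∎

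## 4 A Gap Problem on Tagged Vectors

### 4.1 Problem and Result

Assume $K\ge3$. Let $y=4^b$ be the least power of four with $y\ge\max\{K,y_0\}$, where $y_0\ge16$ is a sufficiently large absolute constant. Put
$$J=(\{0,1\}^b)^K,\qquad L=|J|=y^{K/2},\qquad S=[y^{7y}]\times[y],$$
$$A=y^{|S|},\qquad Q=A^L,\qquad B=A^{2000},\qquad H=A^{2022}.$$
These quantities depend only on $K$. We have $8\mid L$, $\;4K\le L\le y^y$, and $A\ge 2^{L^{14}}$.

A *tag* is a function $\varphi:J\times S\to\{0,1\}^{2b}$. We also regard it as a string of $m=2bL|S|$ bits. There are $2^m=Q$ tags.

Call an integer vector *short* if its entries lie in $\{0,\dots,H-1\}$.

**Theorem 4.1.** *There is a randomized algorithm that, given an $n$-vertex graph $G_0$ with $n$ at least a computable function of $K$, runs in time $f(K)n^{O(1)}$ and outputs:*

- *an integer $N$ with $H^N\le n^{O(1)}$;*
- *a vector $v(\varphi)\in\mathbb Z^L$ for each tag $\varphi$;*
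- *a set $Z$ of nonzero short vectors in $\mathbb Z^N$, each assigned one tag;*
- *a symmetric relation $\sim$ on $Z$.*

*The following hold with probability at least $2/3$.*

- *(Completeness) If $\mathsf{Clique}(G_0)\ge K$, there is an $N\times L$ matrix $X$ with short columns such that each $Xv(\varphi)$ belongs to $Z$ and has tag $\varphi$, and $Xv(\varphi)\sim Xv(\varphi')$ for all $\varphi,\varphi'$, equal or not.*
- *(Soundness) If $\mathsf{Clique}(G_0)<K$, then for all $Y,Y'\subseteq Z$ with $z\sim z'$ for every $z\in Y$ and $z'\in Y'$, one of $Y,Y'$ has both rank less than $3L/2$ and fewer than $2Q^{1-c}$ distinct tags.*

The exponents of $n$ are absolute constants. We prove the theorem in the remainder of this section. There, $o(1)$ refers to $n\to\infty$ with $K$ fixed, and all estimates are effective.

### 4.2 The Construction

We first show that one integer inner product can perform $|S|$ table lookups, with only a constant-factor loss in bit length.

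**Lemma 4.2 (Packing).** *There are a computable injection $E:\{0,\dots,y-1\}^S\to\{1,\dots,A^{21}\}$ and a computable map $D:\mathbb Z\to\{0,\dots,y-1\}^S$ with the following property. Let $a_j\in\{0,\dots,y-1\}^S$ for $j\in J$, let $\iota:S\to J$, and let $\mathbf 1_j$ be the indicator vector of $\iota^{-1}(j)$. Then*
$$D\Big(\sum_{j\in J}E(\mathbf 1_j)E(a_j)\Big)(\sigma)=a_{\iota(\sigma)}(\sigma)\qquad\text{for all }\sigma\in S.$$

*Proof.* Put $y'=y^{7y}$. By Chebyshev's estimates, we can choose distinct primes $p_1,\dots,p_y\in(y,y^3]$ and distinct primes $q_1,\dots,q_{y'}\in(y',y'^3]$.

For $u\in[y']$, let $e_u(a)\in[0,\prod_s p_s)$ be congruent to $a(u,s)$ modulo $p_s$ for every $s$. Let $E(a)\in[1,\prod_u q_u]$ be congruent to $e_u(a)$ modulo $q_u$ for every $u$. The map $E$ is injective, and $\prod_uq_u\le y^{21yy'}=A^{21}$.

Modulo $q_u$, the sum in the statement equals $\sum_je_u(\mathbf 1_j)e_u(a_j)$. This nonnegative integer is less than $Ly^{6y}\le y'<q_u$, so reduction modulo $q_u$ recovers it exactly. Reducing it modulo $p_s$ gives $a_{\iota(u,s)}(u,s)$. We may therefore take $D(x)(u,s)=((x\bmod q_u)\bmod p_s)\bmod y$. ∎

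Identify $\{0,1\}^{2b}$ with $\{0,\dots,y-1\}$, and set
$$v(\varphi)=\big(E(\varphi(j,\cdot))\big)_{j\in J}.$$
These vectors are distinct. Their entries are positive and belong to a set of size $A$. By Fact 2.1,
$$\text{the vectors }v(\varphi)\text{ of any }A^{7L/8}\text{ distinct tags have rank at least }7L/8.\tag{1}$$

**Vectors.** Let $M$ be the least multiple of $K$ for which $\ell:=b|S|M\ge6\log n$, and let $N=300M$. For large $n$, we have $\ell\le7\log n$ and $M\ge L$. Since $A^M=2^{2\ell}$, it follows that $H^N\le n^{O(1)}$.

We divide the coordinates of $z\in\mathbb Q^N$ into four parts:

1. the *head* $\bar z$, with $L$ coordinates;
2. the *data* coordinates $z\langle1\rangle,\dots,z\langle M\rangle$;
3. the *fingerprints* $z[1],\dots,z[K]$, with $M/K$ coordinates each;
4. the *pad*, with the remaining $M_0=N-L-2M\ge0.99N$ coordinates.

Let $Z$ consist of all short vectors whose head is $v(\varphi)$ for some $\varphi$. This $\varphi$ is the tag of the vector.

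**Random choices.** Fix a prime $p\in[H^{1.9N/L},2H^{1.9N/L}]$. For large $n$, we have $p>(3L)!\,H^{3L}$. By considering minors, any collection of at most $3L$ short vectors then has the same rank over $\mathbb F_p$ as over $\mathbb Q$. Choose independently and uniformly:

- an alternating bilinear form $\Phi$ on $\mathbb F_p^N$;
- a matrix $R_x\in\{0,\dots,B-1\}^{(M/K)\times L}$ for each vertex $x$ of $G_0$;
- a *mask* $\mu:[M]\times S\to J$, with components $\mu_1,\dots,\mu_K$.

**Decoding.** Assign to each vertex $x$ an $\ell$-bit codeword $C(x)\in(\{0,1\}^b)^{[M]\times S}$, with pairwise Hamming distances greater than $\ell/4$. The greedy Gilbert–Varshamov construction produces at least $2^{0.18\ell}\ge n$ such words in polynomial time.

For $z,z'\in Z$ and $1\le i<i'\le K$, form the array
$$(g,\sigma)\mapsto D(z\langle g\rangle)(\sigma)\oplus D(z'\langle g\rangle)(\sigma)\oplus\big(\mu_i(g,\sigma),\mu_{i'}(g,\sigma)\big).\tag{2}$$
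Splitting each entry into its two halves gives two $\ell$-bit words. Let $\mathrm{dec}_{ii'}(z,z')$ be the ordered pair of vertices whose codewords are nearest to them, with ties broken in a fixed way.

Define the tag $\chi_{ii'}$ by $\chi_{ii'}(j,\sigma)=(j_i,j_{i'})$. Two tags $\varphi,\varphi'$ are *$(i,i')$-close* if $\varphi\oplus\varphi'\oplus\chi_{ii'}$ has at most $m/40$ ones.

**The relation.** We put $z\sim z'$ if both of the following hold.

- **(R1)** $\Phi(z,z')=0$.
- **(R2)** Whenever the tags of $z,z'$ are $(i,i')$-close, the pair $(x,x')=\mathrm{dec}_{ii'}(z,z')$ is an edge of $G_0$, and each $w\in\{z,z'\}$ satisfies $w[i]=R_x\bar w$ and $w[i']=R_{x'}\bar w$.

This relation is symmetric, and the construction takes time $f(K)n^{O(1)}$.

### 4.3 Completeness

Fix a clique $x_1,\dots,x_K$ of $G_0$, and let
$$\iota(g,\sigma)=\big(C(x_1)(g,\sigma),\dots,C(x_K)(g,\sigma)\big)\oplus\mu(g,\sigma)\in J.$$
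These values are independent and uniform. By the Chernoff bound, with probability $1-o(1)$,
$$|\{g:\iota(g,\sigma)=j\}|\le 2M/L\qquad\text{for all }(j,\sigma).\tag{3}$$

For $P\in\{0,\dots,B-1\}^{M_0\times L}$, define an $N\times L$ matrix $X_P$ by its four groups of rows:

1. The head rows form the identity matrix.
2. Entry $j$ of data row $g$ is $E$ applied to the indicator vector of $\{\sigma:\iota(g,\sigma)=j\}$.
3. The rows of fingerprint $i$ form $R_{x_i}$.
4. The pad rows form $P$.

The columns of $X_P$ are short. The entries of $X_Pv(\varphi)$ are nonnegative and at most $LBA^{21}<H$. Hence this vector belongs to $Z$ and has tag $\varphi$.

**Condition (R2).** Let $z=X_Pv(\varphi)$ and $z'=X_Pv(\varphi')$, and suppose that $\eta=\varphi\oplus\varphi'\oplus\chi_{ii'}$ has at most $m/40$ ones. Lemma 4.2 gives $D(z\langle g\rangle)(\sigma)=\varphi(\iota(g,\sigma),\sigma)$, and likewise for $z'$. The entry of (2) at $(g,\sigma)$ is therefore
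$$\big(C(x_i)(g,\sigma),\,C(x_{i'})(g,\sigma)\big)\oplus\eta(\iota(g,\sigma),\sigma).$$
By (3), the total number of corrupted bits is at most $(2M/L)(m/40)=\ell/10$. This is below half the distance of the code, so $\mathrm{dec}_{ii'}(z,z')=(x_i,x_{i'})$. The fingerprint equations hold by construction. Thus (R2) holds for every $P$.

**Condition (R1).** We show that a suitable pad exists. Fix $\mu$ and the matrices $R_x$. Let $W_P$ be the column space of $X_P$ over $\mathbb F_p$, and let $I$ count the matrices $P$ for which $\Phi$ vanishes on $W_P\times W_P$.

View $\Phi$ as a uniform linear functional on $\bigwedge^2\mathbb F_p^N$. Each $P$ is counted with probability $\pi=p^{-\binom L2}$.

For two pads $P,P'$, let $j=\dim\ker(P-P')$. The identity block and the choice of $p$ give $\dim(W_P\cap W_{P'})=j$. Since $\bigwedge^2W_P\cap\bigwedge^2W_{P'}=\bigwedge^2(W_P\cap W_{P'})$, both pads are counted with probability $\pi^2p^{\binom j2}$. Fact 2.2 now gives
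$$\frac{\mathbb E[I^2]}{\mathbb E[I]^2}\le1+(2B)^{L^2}\sum_{j=1}^L\big(p^{L/2}B^{-M_0}\big)^j=1+o(1),$$
because $p^{L/2}B^{-M_0}\le2^LA^{1921N-1980N}$. By the second moment method, $I>0$ with probability $1-o(1)$. Taking $X=X_P$ for a counted $P$ proves completeness.

### 4.4 Soundness

We establish three properties of the random choices. Each holds with probability $1-o(1)$.

**Claim 4.3.** *There are no $Y,Y'\subseteq Z$, of ranks at least $7L/8$ and $3L/2$ respectively, such that $\Phi$ vanishes on $Y\times Y'$.*

*Proof.* Consider $7L/8$ independent short vectors spanning $U$, and $3L/2$ independent short vectors spanning $U'$. Let $j=\dim(U\cap U')$ and $s=\dim(U+U')=19L/8-j$. These dimensions are the same over $\mathbb F_p$.

Extend a basis of the intersection to bases of $U$ and $U'$. This shows that the wedges $u\wedge u'$, with $u\in U$ and $u'\in U'$, span a space of dimension
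$$\frac{21L^2}{16}-\frac{j(j+1)}2\ \ge\ \frac{21L^2}{16}-\frac{jL}2\ \ge\ 0.55\,Ls.$$
So $\Phi$ vanishes on $U\times U'$ with probability at most $p^{-0.55Ls}\le H^{-1.045Ns}$.

For a given $s$, there are at most $2^{3L}H^{Ns}H^{3Ls}$ choices of the vectors. To see this, choose which of them form a basis of $U+U'$, then choose that basis, and apply Fact 2.1 to the others. The union bound is
$$\sum_{1\le s\le3L}2^{3L}H^{3Ls}H^{-0.045Ns}=o(1).\qquad∎$$

**Claim 4.4.** *For all distinct vertices $x,x'$, we have $\dim\ker(R_x-R_{x'})<L/4$.*

*Proof.* By Fact 2.2 and $L\ge4K$, a fixed pair fails with probability at most $(2B)^{L^2}B^{-M}$. There are fewer than $n^2$ pairs, and $B^M\ge n^3$. ∎

Call a subspace *small* if it is spanned by fewer than $3L/2$ short vectors. A vertex $x$ is *visible* from a pair $(U,U')$ of small subspaces if there are $z\in Z\cap U$, $z'\in Z\cap U'$, indices $i<i'$, and $h\in[K]$ such that $x$ occurs in $\mathrm{dec}_{ii'}(z,z')$ and $z[h]=R_x\bar z$.

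**Claim 4.5.** *From every pair of small subspaces, fewer than $t:=1000KL$ vertices are visible.*

*Proof.* Fix the mask and the pair $(U,U')$. Decoding does not depend on the matrices $R_x$. By Fact 2.1, there is therefore a fixed list of at most $\Lambda=2K^3H^{3L}$ triples $(x,z,h)$ that could witness visibility.

Since $\bar z\ne0$, each triple satisfies $z[h]=R_x\bar z$ with probability at most $B^{-M/K}$. These events are independent for distinct $x$. There are at most $H^{3LN}$ pairs of small subspaces, so the failure probability is at most
$$H^{3LN}\,\Lambda^t\,B^{-tM/K}=\Lambda^tA^{(2022\cdot900-2000\cdot1000)LM}=o(1).\qquad∎$$

Assume that all three claims hold. Let $Y,Y'\subseteq Z$ satisfy $z\sim z'$ for all $z\in Y$ and $z'\in Y'$, and suppose that the conclusion of soundness fails for them. We find a $K$-clique in $G_0$.

**Both sides have low rank.** By Claim 4.3, one side, say $Y$, has rank less than $3L/2$. It must then have at least $2Q^{1-c}$ tags, so its rank is at least $7L/8$ by (1). Applying Claim 4.3 again, $Y'$ has rank less than $3L/2$. Hence $Y'$ also has at least $2Q^{1-c}$ tags. The spans $U$ of $Y$ and $U'$ of $Y'$ are both small.

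**Each pair of indices yields an edge.** Fix $i<i'$. We greedily match tags of $Y$ with $(i,i')$-close tags of $Y'$. While fewer than $Q^{1-c}$ pairs have been matched, each side has more than $Q^{1-c}$ unused tags. Fact 2.3, with one side translated by $\chi_{ii'}$, then gives another pair.

We obtain at least $Q^{1-c}$ pairs $(z,z')\in Y\times Y'$ with close tags, where the tags of the vectors $z$ are distinct. By (R2), each pair decodes to an edge whose endpoints are visible from $(U,U')$. By Claim 4.5, at least
$$Q^{1-c}/t^2\ge A^{7L/8}$$
of the pairs decode to the same ordered edge. Call it $(x_{i,i'},x_{i',i})$.

By (1), we can choose $7L/8$ of the corresponding vectors $z$ with independent heads. Let $W_{ii'}=W_{i'i}\subseteq U$ be their span. The map $z\mapsto\bar z$ is injective on this space. By (R2) and linearity, every $z\in W_{ii'}$ satisfies
$$z[i]=R_{x_{i,i'}}\bar z\qquad\text{and}\qquad z[i']=R_{x_{i',i}}\bar z.\tag{4}$$

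**The edges agree.** Let $i,i',i''$ be distinct. Since $\dim U<3L/2$,
$$\dim(W_{ii'}\cap W_{ii''})>2\cdot\frac{7L}8-\frac{3L}2=\frac L4.$$
By (4), the head map embeds this intersection in $\ker(R_{x_{i,i'}}-R_{x_{i,i''}})$. Claim 4.4 gives $x_{i,i'}=x_{i,i''}$.

Thus $x_i:=x_{i,i'}$ does not depend on $i'$. The vertices $x_1,\dots,x_K$ are pairwise adjacent, so they form a $K$-clique. This completes the proof of Theorem 4.1. ∎

## 5 Hardness for Combinatorial Problems

### 5.1 Clique versus Biclique

Set
$$e=\lceil6100/\varepsilon\rceil,\qquad k=Q^e,\qquad d=8000(e+1).$$
The length $d$ depends only on $\varepsilon$. We need the following disperser.

**Claim 5.1.** *There are $k$ tuples of tags $(\varphi_{a,1},\dots,\varphi_{a,d})$, indexed by $a\in[k]$, such that the tuples of any $Q$ indices together contain at least $2Q^{1-c}$ distinct tags.*

*Proof.* Choose all entries independently and uniformly. A fixed set of fewer than $2Q^{1-c}$ tags contains all entries of a given tuple with probability at most
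$$(2Q^{-c})^d\le Q^{-cd/2}=Q^{-e-1}.$$
A union bound over sets of tags and sets of $Q$ indices bounds the failure probability by $2^Qk^QQ^{-(e+1)Q}<1$. ∎

Exhaustive search finds such tuples in time depending only on $K$ and $\varepsilon$.

*Proof of Theorem 1.1.* We may assume $K\ge3$ by adding universal vertices and increasing $K$ accordingly. We may assume that $n$ is sufficiently large in terms of $K$ by adding isolated vertices. Apply Theorem 4.1, and condition on its conclusions.

The graph $G$ is the disjoint union of graphs $G_\nu$, one for each multiset $\nu$ of $N$ short vectors in $\mathbb Z^L$. The multiset $\nu$ is a guess for the rows of $X$.

A vertex of $G_\nu$ is a tuple $(a;z_1,\dots,z_d)\in[k]\times Z^d$ satisfying two conditions.

- **(V1)** Each $z_i$ has tag $\varphi_{a,i}$.
- **(V2)** The multiset of rows of the $N\times d$ matrix $(z_1\,|\cdots|\,z_d)$ is the image of $\nu$ under
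$$\xi\mapsto\big(\langle\xi,v(\varphi_{a,1})\rangle,\dots,\langle\xi,v(\varphi_{a,d})\rangle\big).$$

Distinct vertices $(a;z_1,\dots,z_d)$ and $(a';z'_1,\dots,z'_d)$ of $G_\nu$ are adjacent if $z_i\sim z'_{i'}$ for all $i,i'\in[d]$.

**Size.** There are at most $(N+1)^{H^L}$ multisets $\nu$. This is at most $n$ for large $n$, since $N=O(\log n)$ and $H^L$ depends only on $K$. Each $G_\nu$ has at most $kH^{dN}=k\,n^{O(1/\varepsilon)}$ vertices. The bound on the running time follows.

**Completeness.** Let $X$ be given by Theorem 4.1, and let $\nu$ be its multiset of rows. The $k$ tuples
$$\big(a;\,Xv(\varphi_{a,1}),\dots,Xv(\varphi_{a,d})\big),\qquad a\in[k],$$
satisfy (V1) and (V2), and form a clique in $G_\nu$.

**Soundness.** Suppose that $G_0$ has no $K$-clique, but $G$ contains $K_{r,r}$ with $r=Q^{6100}$. This biclique lies in a single $G_\nu$. Let $Y,Y'\subseteq Z$ be the sets of vectors that occur on its two sides. By Theorem 4.1, we may assume that $Y$ has rank less than $3L/2$ and fewer than $2Q^{1-c}$ tags.

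By Claim 5.1 and (V1), the vertices on the side of $Y$ use fewer than $Q$ indices $a$. Fix one index, and map each vertex $(a;z_1,\dots,z_d)$ on this side to
$$z_1+Hz_2+\dots+H^{d-1}z_d\in\mathrm{span}(Y).$$
The map is injective, because the $z_i$ are short. By (V2), its images are rearrangements of one another. Lemma 3.2 bounds their number by
$$2^{4C_0L^3}H^{3L}\le Q\cdot Q^{6066},$$
where we used $Q\ge2^{L^{14}}$ and took $y_0$ large enough.

This side therefore has fewer than $Q^{6068}<r$ vertices, a contradiction. Hence $\mathsf{Biclique}(G)<Q^{6100}\le k^\varepsilon$. ∎

### 5.2 Maximum Balanced Biclique and Maximum Induced Matching

We use two transformations from [CCK+17, Section 5.4]. Both produce bipartite graphs on $V(G)\times\{1,2\}$.

- In $G^+$, the vertices $(u,1)$ and $(w,2)$ are adjacent if $u=w$ or $uw\in E(G)$.
- In $G^-$, they are adjacent if $u=w$ or $uw\notin E(G)$.

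**Lemma 5.2** ([CCK+17]). *Both $\mathsf{Biclique}(G^+)$ and $\mathsf{IM}(G^-)$ lie between $\mathsf{Clique}(G)$ and $2\,\mathsf{Biclique}(G)+1$.*

*Proof.* The two copies of a clique form a biclique in $G^+$ and an induced matching in $G^-$.

Given $K_{s,s}$ in $G^+$, choose $\lfloor s/2\rfloor$ vertices on its left side, and $\lfloor s/2\rfloor$ vertices on its right side that are not copies of these. They give a biclique in $G$.

Given an induced matching of size $s$ in $G^-$, take the left ends of $\lfloor s/2\rfloor$ edges and the right ends of $\lfloor s/2\rfloor$ other edges. No edge of $G^-$ joins these two sets, so they also give a biclique in $G$. ∎

*Proof of Corollary 1.2.* We may assume $\varepsilon<1$. Apply Theorem 1.1 with $\varepsilon/2$, and then Lemma 5.2. In the completeness case, both optima are at least $k$. In the soundness case, both are less than $2k^{\varepsilon/2}+1\le k^\varepsilon$, since $k^{\varepsilon/2}\ge Q\ge3$. ∎

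## 6 Conclusion and Discussions

For Biclique, no FPT algorithm improves the exponent of the trivial ratio $k$, unless Clique has a randomized FPT algorithm. It would be desirable to derandomize the reduction. The main obstacle appears to be an explicit substitute for the form $\Phi$.

Total inapproximability from W[1] remains open for both Clique and Biclique. The Kővári–Sós–Turán argument of [CCK+17] shows what a much stronger form of Theorem 1.1 would entail. If $k^\varepsilon$ could be replaced by $o(\log k)$, every $k$-vertex subgraph would have density $o(1)$ in the soundness case. This would derive the Parameterized Inapproximability Hypothesis from the hardness of W[1], which is itself a central open problem.
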